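\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GOE}{\mathrm{GOE}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title{Cutoff profiles of the biased card shuffling\\ from every deck and in separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zhang proved that, for a fixed bias, the worst-case total-variation distance of the biased card shuffling has a GOE Tracy--Widom cutoff profile. We find the profile in the same window from every starting deck. It is the tail of the maximum of the parabolic Airy$_2$ process minus an explicit penalty. We also show that the GOE profile holds for the separation distance, and that for both worst-case distances the error is $O(N^{-1/3}\log N/(1-q))$, uniformly in the parameter $q$. Finally, we prove cutoff at an explicit time for decks that mix before this window. The proofs compare the shuffle with last passage percolation, up to logarithmic errors.
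\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{(Metropolis) biased card shuffling} with $N\ge2$ cards and parameter $q\in(0,1)$. A \emph{deck} is a permutation $\lambda\in S_N$ of $[N]=\{1,\dots,N\}$, with card $\lambda(i)$ at site $i$. Two neighboring cards are exchanged at rate $1$ if they are in increasing order, and at rate $q$ otherwise. The chain is reversible for the Mallows measure $\pi(\lambda)\propto q^{\#\{i<j:\lambda(i)<\lambda(j)\}}$. With $P_t$ its transition kernel, let
\[
d_\lambda(t)=\|P_t(\lambda,\cdot)-\pi\|_{\mathrm{TV}},\qquad d(t)=\max_\lambda d_\lambda(t),\qquad
s(t)=\max_{\lambda,\sigma}\Big(1-\frac{P_t(\lambda,\sigma)}{\pi(\sigma)}\Big).
\]
The last quantity is the separation distance, and $d\le s$. Throughout we write
\[
\eps=1-q,\qquad t_N(\tau)=2\eps^{-1}(N+\tau N^{1/3}).
\]
Zhang \cite{Zh} proved that, for fixed $q$ and $\tau$,
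\begin{equation}\label{eq:zhang}
\lim_{N\to\infty}d(t_N(\tau))=1-F_{\GOE}(2^{2/3}\tau),
\end{equation}
where $F_{\GOE}$ is the GOE Tracy--Widom distribution function.

Our first result removes the maximum over the starting deck, with no assumption on that deck. Let $\cA$ be the stationary Airy$_2$ process. For $k\in[N-1]$ put
\[
u_k=N^{-2/3}(k-N/2),\qquad e_\lambda(k)=\min_{0\le x\le N}\big|\lambda([x])\,\triangle\,[k]\big| .
\]
So $e_\lambda(k)$ is the least number of mistakes made when one tries to split off the cards $1,\dots,k$ as a left part of the deck.

\begin{theorem}\label{thm:deck}
Suppose that $q=q_N$ satisfies $\eps N^{1/3}/\log N\to\infty$. Then for every $\tau\in\mathbb R$,
\[
\lim_{N\to\infty}\ \max_{\lambda\in S_N}\Big|d_\lambda(t_N(\tau))-\PP\Big[\max_{k\in[N-1]}\big\{\cA(u_k)-u_k^2-N^{-1/3}e_\lambda(k)\big\}>\tau\Big]\Big|=0 .
\]
\end{theorem}

We have $e_\lambda\ge0=e_{\id}$, and $\PP[\sup_u\{\cA(u)-u^2\}\le\tau]=F_{\GOE}(2^{2/3}\tau)$ by \cite{Jo}. Hence Theorem~\ref{thm:deck} contains \eqref{eq:zhang}. For another example, let $N$ be even and reverse each half of the identity. Then $e_\lambda(k)=|k-N/2|$ when $|k-N/2|\le N/4$, and the profile is the GUE tail $\PP[\cA(0)>\tau]$.

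The second result upgrades \eqref{eq:zhang} to a lower bound on every transition probability, valid for all $N$ and $q$. Let $Z_n$ be half the largest eigenvalue of $X^{\mathsf T}X$, where $X$ is an $n\times(n-1)$ matrix of independent real standard Gaussians. Set $Z_n=0$ for $n\le1$.

\begin{theorem}\label{thm:sep}
Let $L$ be a positive integer and $\Delta=N^3\eps^{-1}e^{-\eps L}$. For all $N\ge2$, $q\in(0,1)$ and $t\ge0$,
\begin{equation}\label{eq:finite}
\PP[Z_{N-4L}>\eps t]-2\Delta\le d(t)\le s(t)\le \PP[Z_{N+2L}>\eps t-32L]+5\Delta .
\end{equation}
Moreover, for each $K$ there is $C_K$, depending only on $K$, such that whenever $|\tau|\le K$ and $t_N(\tau)\ge0$, both $d(t_N(\tau))$ and $s(t_N(\tau))$ differ from $1-F_{\GOE}(2^{2/3}\tau)$ by at most
\[
\frac{C_K\log N}{(1-q)N^{1/3}} .
\]
\end{theorem}

The third result locates the cutoff for decks that may mix earlier. For $0\le x\le N$ and $k\in[N-1]$ let
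\[
a_\lambda(x,k)=\#\{i\le x:\lambda(i)\le k\},\qquad b_\lambda(x,k)=\#\{i>x:\lambda(i)>k\}=a_\lambda(x,k)+N-x-k .
\]
Call $(x,k)$ \emph{active} if both numbers are positive. Let $\rho(\lambda)$ be the maximum of $(\sqrt{a_\lambda}+\sqrt{b_\lambda})^2$ over the active pairs.

\begin{theorem}\label{thm:cut}
Suppose that $q_N$ and $\lambda_N\in S_N$ satisfy $\eps\rho(\lambda_N)/\log N\to\infty$. Then $d_{\lambda_N}(\theta\rho(\lambda_N)/\eps)$ tends to $1$ if $0<\theta<1$, and to $0$ if $\theta>1$.
\end{theorem}

For a uniformly chosen deck, with high probability $a_\lambda(x,k)=xk/N+o(N)$ for all $x,k$, so $\rho(\lambda)=(1+o(1))N$. A typical deck therefore mixes in half the worst-case time.

All our estimates are uniform as $q\to0$, so the total-variation statements extend to $q=0$ by continuity. There $d(t)=\PP[Z_N>t]$ by \cite{BGR}, and \cite{Ma} shows that the power $N^{-1/3}$ in Theorem~\ref{thm:sep} cannot be improved with this centering. Two questions are not settled here. We do not know the best logarithmic factor in that theorem. Also, before the window $t_N(\tau)$, our two-sided comparison with last passage percolation needs a combinatorial condition on the deck (Corollary~\ref{cor:lpp}). For other decks at those times we prove cutoff, but do not identify a profile.

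\subsection{Background and related works}

The chain goes back to Diaconis and Ram \cite{DR}. For fixed $q$, the order of its mixing time was found in \cite{BBHM} (see also \cite{GPR}), and Labb\'e and Lacoin \cite{LL} established cutoff. Bufetov and Nejjar \cite{BN} conjectured \eqref{eq:zhang}. Separation profiles of other shuffles are studied in \cite{FN}.

\medskip\noindent\textbf{The exclusion process.}
If the cards $1,\dots,k$ are regarded as particles and the others as holes, the shuffle becomes the asymmetric simple exclusion process (ASEP) on $[N]$. Its worst-case profile is GUE Tracy--Widom \cite{BN}. See \cite{HS} for one open boundary and \cite{LL2} for cutoff under a vanishing bias. The work closest to Theorem~\ref{thm:deck} is by Henriquez Bernal and Nejjar \cite{HN}. They obtain the profile of this single-species process from any initial state whose extension to $\Z$ obeys a KPZ-type limit theorem. For the shuffle, all $N-1$ projections must be controlled together.

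\medskip\noindent\textbf{The oriented swap process.}
At $q=0$ the chain is the oriented swap process of \cite{AHR}. Bufetov, Gorin and Romik \cite{BGR} identified its absorbing time in law with a point-to-line last passage time, hence with $Z_N$. Inequality \eqref{eq:finite} says that this identity survives for $q>0$, up to a time change and a shift of order $\eps^{-1}\log(N/\eps)$.

\subsection{Our contribution and main tools}

As in \cite{BGR,Zh}, we pass to the multi-species ASEP on $\Z$ and use the shift-invariance of \cite{BGW}. As in \cite{BN,Zh}, the passage uses the Hecke algebra and an extension of the deck by holes on the left and particles on the right. To handle every deck and every $q$, we replace the Mallows elements of those papers by an exact first-moment formula, based on G\"artner's exponential transform \cite{Ga}. The final approach to equilibrium uses the exponential weights of \cite{GPR}.

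The limit \eqref{eq:zhang} was derived from the convergence of ASEP to the KPZ fixed point \cite{QS}; see \cite{ACH} for the multi-species scaling limit. We use instead a coupling of the whole ASEP height function with that of the totally asymmetric process (TASEP). At a single site, the underlying identity is due to Borodin \cite{Bo} and Borodin and Olshanski \cite{BO}. To couple all sites at once, we write the stochastic six-vertex model with the $q$-oscillator operator of Bazhanov and Sergeev \cite{BS} and use its quantum group symmetry.

\subsection*{Notations}
The letter $L$ always denotes a positive integer, and $\Delta=N^3\eps^{-1}e^{-\eps L}\ge N^3q^L/\eps$. The decreasing deck is $w_0$. A maximum over the empty set is $0$. We write $(v;q)_n=\prod_{i=0}^{n-1}(1-vq^i)$, and $\binom nk_q$ for the $q$-binomial coefficient.

\subsection*{Organization of the remaining text}
Section~\ref{sec:main} states three propositions and derives the theorems from them. The propositions are proved in Sections~\ref{sec:hecke}, \ref{sec:coal} and \ref{sec:coup}.

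\section{Preliminaries and main steps}\label{sec:main}

\subsection{The Mallows measure}

The \emph{$k$-projection} of a deck has particles at the cards $1,\dots,k$ and holes elsewhere. Encode it by the Young diagram $Y_k(\lambda)$ whose $i$-th row counts the holes to the right of the $i$-th particle from the left. Under $\pi$, this diagram has law proportional to $q^{|Y|}$ on the diagrams inside a $k\times(N-k)$ rectangle. Let $\cN_L$ be the set of decks for which every $Y_k$ has at most $L$ rows and at most $L$ columns.

\begin{lemma}\label{lem:mallows}
We have $\pi(\cN_L)\ge1-\Delta$.
\end{lemma}
\begin{proof}
On the diagrams whose first row has length $j$, deleting that row is injective and multiplies the weight by $q^{-j}$. So these diagrams have probability at most $q^j$. The same holds for columns. Summing over $j>L$ and over $k$ gives at most $2Nq^L/\eps\le\Delta$.
\end{proof}

\subsection{The processes and known inputs}

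Let $\lambda_t$ be the shuffle started from $\lambda$. Let $\zeta_t:\Z\to\Z$ be the process with the same rates on $\Z$, started from the identity, and set
\[
J_t(x,y)=\#\{i>y:\zeta_t(i)\le x\}=x-y+\#\{i\le y:\zeta_t(i)>x\}.
\]
Raising $x$ by one, or lowering $y$ by one, increases $J_t$ by $0$ or $1$.

\medskip\noindent\textbf{Basic coupling.}
Each edge $(y,y+1)$ carries a rate $1$ clock, which puts its two labels in decreasing order, and a rate $q$ clock, which puts them in increasing order. All processes use the same clocks. A \emph{counting function} of a particle configuration is a function $g$ for which $g(y)-g(y-1)$ is the occupation of $y$. The two clocks replace $g(y)$ by, respectively,
\[
\max\{g(y-1),g(y+1)-1\}\qquad\text{and}\qquad\min\{g(y-1)+1,g(y+1)\}.
\]
Both rules are monotone. So two counting functions stay ordered on $\{0,\dots,N\}$ if they are ordered there initially, and are ordered at $0$ and $N$ at all times.

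\begin{lemma}\label{lem:lower}
For every deck $\lambda$ and $t\ge0$,
\[
d_\lambda(t)\ge\PP\big[J_t(x,N-k)<a_\lambda(x,k)-L\text{ for some }(x,k)\big]-\Delta .
\]
\end{lemma}
\begin{proof}
Fix $(x,k)$. Both $a_{\lambda_t}(\cdot,k)$ and $a_\lambda(x,k)-J_t(x,\cdot)$ are counting functions. The first is at least the second at time $0$, since $J_0(x,y)=(x-y)_+$. The same holds at $0$ and $N$ at all times, since $J_t(x,0)\ge x$ and $J_t(x,N)\ge0$. Hence, on the event in the statement, $a_{\lambda_t}(N-k,k)>L$ for some $k$. Then $\lambda_t\notin\cN_L$, and Lemma~\ref{lem:mallows} applies.
\end{proof}

\noindent\textbf{Shift-invariance.}
If $x_1\le\dots\le x_n$ and $y_1\ge\dots\ge y_n$, then
\begin{equation}\label{eq:shift}
\big(J_t(x_i,y_i)\big)_{i\le n}\overset{d}{=}\big(J_t(0,y_i-x_i)\big)_{i\le n}.
\end{equation}
Indeed, the ASEP limit of \cite[Theorem 1.2]{BGW} (used also in \cite{BGR} and \cite[Section 5]{Zh}) says that the law is unchanged when one point is moved by $(1,1)$, if the ordering holds before and after the move. We may take the points distinct. Move those with the smallest $x_i$, one at a time and starting from the largest index. Repeat until all $x_i$ agree, and then translate.

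\medskip\noindent\textbf{TASEP and last passage percolation.}
Let $J^0_t(y)$ denote $J_t(0,y)$ for $q=0$. Let $G(i,j)$ be the last passage time from $(1,1)$ to $(i,j)$ with independent rate $1$ exponential weights, and let $G(i,j)=0$ if $\min(i,j)\le0$. Under the usual identification,
\begin{equation}\label{eq:lpp}
J_t^0(j-i)\ge i\iff G(i,j)\le t .
\end{equation}
We use the following known facts.
\begin{itemize}
\item[(F1)] $G(i,j)/(\sqrt i+\sqrt j)^2\to1$ in probability as $i,j\to\infty$ with $i/j$ and $j/i$ bounded \cite{Ro}.
\item[(F2)] For $r\in(0,1)$ there is a field $G^r\ge G$ on $\Z_{\ge0}^2$, with $G^r(0,0)=0$, whose increments across the edges of any down-right path are independent exponentials. Their rate is $1-r$ on horizontal edges and $r$ on vertical edges. For $r=\sqrt j/(\sqrt i+\sqrt j)$, the mean of $G^r(i,j)$ is $(\sqrt i+\sqrt j)^2$, and its variance is $O((i+j)^{2/3})$ uniformly over $i/j\in[1/2,2]$. See \cite{BCS,Se}.
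\item[(F3)] $\max_{i+j=n}G(i,j)$ has the law of $Z_n$; see \cite{BR} and \cite[Section 2]{FW}.
\item[(F4)] $\PP[Z_n\le2n+2vn^{1/3}]=F_{\GOE}(2^{2/3}v)+O(n^{-1/3})$, locally uniformly in $v$. For odd $n$ this follows from \cite[Theorem 1]{Ma}, which gives the error $O(n^{-2/3})$ for $2Z_n$ with a centering $4n-4+O(1/n)$ and a scale $2^{4/3}n^{1/3}(1+O(1/n))$. Even $n$ follow since $Z_n$ is stochastically increasing.
\item[(F5)] As $T\to\infty$, the process $T^{-1/3}(T-y-2J^0_{2T}(y))$, with $y=\lfloor2T^{2/3}u\rfloor$, converges in law to $\cA(u)-u^2$, locally uniformly in $u$. See \cite{FO,MQR}, or the case $q=0$ of \cite{ACH}.
\item[(F6)] Almost surely $\cA(u)-u^2\to-\infty$ as $|u|\to\infty$. By the Brownian Gibbs property, the law of $\cA$ on a compact interval is absolutely continuous with respect to that of a Brownian motion of variance $2$ started from a standard Gaussian \cite{CH}.
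\end{itemize}

\subsection{Proofs of the main results}

The first proposition is a converse to Lemma~\ref{lem:lower}. Let $\cG_t$ be the event that $J_t(x,N-k)\ge a_\lambda(x,k)+L$ for every active pair $(x,k)$.

\begin{prop}\label{prop:hecke}
For every deck $\lambda$ and $t\ge0$, we have $\PP[\lambda_t\in\cN_L]\ge\PP[\cG_t]-\Delta$.
\end{prop}

The second says that little time is needed once $\cN_L$ is reached.

\begin{prop}\label{prop:coal}
If $\lambda\in\cN_L$, then $d_\lambda(16L/\eps)\le2\Delta$.
\end{prop}

With the Markov property, these give, for every deck,
\begin{equation}\label{eq:upper}
d_\lambda(t+16L/\eps)\le\PP[\cG_t^c]+3\Delta .
\end{equation}
The third proposition removes the dependence on $q$.

\begin{prop}\label{prop:coup}
For $t\ge0$ and a finite interval of sites $y$, the vectors $J_t(0,\cdot)$ and $J^0_{\eps t}$ can be coupled so that, for all these $y$ and all integers $j\ge0$,
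\[
J_t(0,y)\ge J^0_{\eps t}(y),\qquad \PP\big[J_t(0,y)-J^0_{\eps t}(y)\ge j\ \big|\ J^0_{\eps t}\big]\le q^j/\eps .
\]
\end{prop}

Call $(x,k)\in[N-1]^2$ a \emph{corner} of $\lambda$ if $\lambda(x)\le k<\lambda(x+1)$ and $\lambda^{-1}(k)\le x<\lambda^{-1}(k+1)$. Say that the corners are \emph{ordered} if they can be listed with both coordinates nondecreasing. The corners form Fulton's essential set of the reversed deck, and they are ordered exactly when $\lambda$ avoids the pattern $3412$ \cite{Fu}; we do not need this. For $\ell\in\Z$, let $G_\lambda^{(\ell)}$ be the maximum of $G(a_\lambda+\ell,b_\lambda+\ell)$ over the active pairs.

\begin{cor}\label{cor:lpp}
If the corners of $\lambda$ are ordered, then for all $t\ge0$,
\[
\PP[G^{(-2L)}_\lambda>\eps t]-2\Delta\le d_\lambda(t)\le\PP[G_\lambda^{(L)}>\eps t-16L]+3\Delta .
\]
For an arbitrary deck, the lower bound holds with $G_\lambda^{(-2L)}$ replaced by any one term of the maximum.
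\end{cor}
\begin{proof}
Suppose that an active pair is not a corner. Then one of $\lambda(x)>k$, $\lambda(x+1)\le k$, $\lambda^{-1}(k)>x$, $\lambda^{-1}(k+1)\le x$ holds. Move accordingly to $(x-1,k)$, $(x+1,k)$, $(x,k-1)$ or $(x,k+1)$. This raises one of $a_\lambda,b_\lambda$ by one, fixes the other, and does not increase $J_t(x,N-k)-a_\lambda(x,k)$. So only corners matter, both in $\cG_t$ and in $G^{(\ell)}_\lambda$.

By \eqref{eq:shift}, the variables $J_t(x,N-k)$ at the corners have the joint law of the variables $J_t(0,b_\lambda-a_\lambda)$. Proposition~\ref{prop:coup} and \eqref{eq:lpp} then give $\PP[\cG_t]\ge\PP[G_\lambda^{(L)}\le\eps t]$. The upper bound follows from \eqref{eq:upper}; it is trivial for $t<16L/\eps$.

If $G_\lambda^{(-2L)}>\eps t$, take the first corner with $J^0_{\eps t}(b_\lambda-a_\lambda)<a_\lambda-2L$. At this corner $J_t(0,b_\lambda-a_\lambda)<a_\lambda-L$, with conditional probability at least $1-\Delta$. Now use Lemma~\ref{lem:lower}. For a single pair, this argument needs only translation invariance.
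\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We first show that $1-s(t)$ equals $c_t:=P_t(\id,w_0)/\pi(w_0)$. For every deck $w$ we have $a_{w_0}\le a_w\le a_{\id}$. So, under the basic coupling, if the chain from $w_0$ is at $\id$, then the chain from $w$ is too. By reversibility,
\[
\frac{P_t(\id,w)}{\pi(w)}=\frac{P_t(w,\id)}{\pi(\id)}\ge\frac{P_t(w_0,\id)}{\pi(\id)}=c_t .
\]
By \eqref{eq:expand} below, $P_t=\sum_wP_t(\id,w)T_w$ for certain Markov kernels $T_w$ that do not depend on $t$. Letting $t\to\infty$ shows that $\sum_w\pi(w)T_w(\lambda,\sigma)=\pi(\sigma)$. Hence $P_t(\lambda,\sigma)\ge c_t\pi(\sigma)$ for all $\lambda,\sigma$, as claimed.

Next we use a standard reversibility argument (cf.\ \cite{AD}), with two unequal times. Let $f=P_t(\id,\cdot)/\pi$ and $g=P_{t'}(w_0,\cdot)/\pi$. Then $c_{t+t'}=\sum_\sigma\pi(\sigma)f(\sigma)g(\sigma)$. Since $fg\ge\min(f,1)+\min(g,1)-1$, we get
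\[
s(t+t')\le d_{\id}(t)+d_{w_0}(t').
\]
For $t'=16L/\eps$ the last term is at most $2\Delta$, because $w_0\in\cN_L$.

The corners of $\id$ are the pairs $(k,k)$, with $a_{\id}=k$ and $b_{\id}=N-k$. By (F3), $G_{\id}^{(-2L)}$ has the law of $Z_{N-4L}$, and $G_{\id}^{(L)}$ is stochastically at most $Z_{N+2L}$. Corollary~\ref{cor:lpp} now gives \eqref{eq:finite}.

For the last assertion we may assume that $N$ is large and $\eps N^{1/3}\ge\log N$, since otherwise it holds by enlarging $C_K$. Take $L=\lceil6\eps^{-1}\log N\rceil\le7N^{1/3}$, so that $\Delta\le N^{-2}$. By (F4), both sides of \eqref{eq:finite} at $t=t_N(\tau)$ equal $1-F_{\GOE}(2^{2/3}\tau)+O(LN^{-1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deck}]
The idea is that only pairs with $x-k=O(N^{1/3})$ matter, and these can be moved onto the ordered family $(k,k)$. Take $L=\lceil6\eps^{-1}\log N\rceil=o(N^{1/3})$, so that $\Delta\to0$. Let $t$ be either $t_N(\tau)$ or $t_N(\tau)-16L/\eps$. Define
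\[
U(y)=N^{-1/3}\big(N-y-2J_t(0,y)\big),\qquad V(x,k)=N^{-1/3}\big(x+k-2J_t(x,N-k)\big).
\]
By \eqref{eq:shift}, along any family of pairs with both coordinates nondecreasing,
\begin{equation}\label{eq:VU}
\big(V(x,k)\big)\overset d=\big(U(N-x-k)\big).
\end{equation}
Let $D_\lambda(x,k)=|\lambda([x])\triangle[k]|=x+k-2a_\lambda(x,k)\ge|x-k|$, and let
\[
X_\lambda=\max_{x,k}\big\{V(x,k)-N^{-1/3}D_\lambda(x,k)\big\}=2N^{-1/3}\max_{x,k}\big\{a_\lambda(x,k)-J_t(x,N-k)\big\}.
\]
By Lemma~\ref{lem:lower} and \eqref{eq:upper}, it suffices to show that $\PP[X_\lambda>\pm2LN^{-1/3}]$ is within $o(1)$ of the probability in the theorem, uniformly in $\lambda$. Let $M$ be a large constant. Call an event \emph{rare} if its probability vanishes as $N\to\infty$ and then $M\to\infty$.

\smallskip\noindent\emph{Step 1: the process $U$.}
Define $U^0$ like $U$, with $J^0_{\eps t}$ in place of $J_t(0,\cdot)$. By Proposition~\ref{prop:coup} and a union bound, $\max_{|y|\le N}|U(y)-U^0(y)|\le2LN^{-1/3}$ with probability tending to one. So by (F5),
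\begin{equation}\label{eq:airy}
U(\lfloor2N^{2/3}u\rfloor)\to\cA(u)-u^2-\tau\quad\text{in law, locally uniformly in }u.
\end{equation}
We claim that the event
\begin{equation}\label{eq:tail}
U(y)>-1\quad\text{for some }y\text{ with }2MN^{2/3}\le|y|\le N
\end{equation}
is rare. Let $n=N+\lceil N^{1/3}\rceil+2$. Given such a $y$, choose $i+j=n$ with $j-i\in\{y,y+1\}$. As $U^0\ge U$, we have $J^0_{\eps t}(j-i)<i$, so $G(i,j)>\eps t\ge2n-(2|\tau|+3)n^{1/3}$. By the symmetry of $G$, it is enough to consider $i\ge i_0:=\lceil n/2+Mn^{2/3}/2\rceil$.

Apply (F2) with the value of $r$ belonging to $(i_0,n-i_0)$. Then $G^r(i_0,n-i_0)$ has mean at most $2n-M^2n^{1/3}/2$ and variance $O(n^{2/3})$. For $i\ge i_0$, the differences $G^r(i,n-i)-G^r(i_0,n-i_0)$ form a random walk, whose steps have bounded variance and mean at most $-2Mn^{-1/3}$. By Kingman's bound, its maximum has expectation $O(n^{1/3}/M)$. The claim follows from the inequalities of Chebyshev and Markov. In particular, $\max_{|y|\le N}U(y)$ is tight.

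\smallskip\noindent\emph{Step 2: localization.}
Let $h=\lceil MN^{1/3}\rceil$. The \emph{core} is the set of pairs with $|u_k|\le M$ and $|x-k|\le h$. Each term of $X_\lambda$ is at most
\[
V(x,k)-N^{-1/3}|x-k|=2N^{-1/3}\big(\min(x,k)-J_t(x,N-k)\big),
\]
and this does not increase as $x$ moves away from $k$. So a term outside the core is bounded either by $V(k,k)$ with $|u_k|>M$, or by one of $V(k\pm h,k)-M$. Apply \eqref{eq:VU} and Step 1 to the three families $(k,k)$ and $(k\pm h,k)$. Outside a rare event that does not depend on $\lambda$, all these bounds are at most $-1$, and also $\max_kV(k,k)\le M-1$.

\smallskip\noindent\emph{Step 3: moving to the diagonal.}
For $x<x'$, the difference $J_t(x',y)-J_t(x,y)$ counts the labels in $(x,x']$ to the right of $y$. Hence $V(x',k)-V(x,k)$ is monotone in $k$. If $k_\pm$ are the extreme values of $k$ in the core, then throughout the core
\[
|V(x,k)-V(k,k)|\le\max_\pm|V(x,k_\pm)-V(k,k_\pm)| .
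\]
By \eqref{eq:VU} and \eqref{eq:airy}, the two processes $V(\cdot,k_\pm)$ have continuous limits on the scale $N^{2/3}$. Since $h=o(N^{2/3})$, the maximum of the right side over the core tends to $0$ in probability. Put
\[
X'_\lambda=\max_{|u_k|\le M}\{V(k,k)-N^{-1/3}e_\lambda(k)\}=\max_{|u_k|\le M}\max_x\{V(k,k)-N^{-1/3}D_\lambda(x,k)\}.
\]
Here the terms with $|x-k|>h$ are at most $-1$ when $\max_kV(k,k)\le M-1$. So, outside a rare event, $\max(X_\lambda,-1)$ and $\max(X'_\lambda,-1)$ differ by $o(1)$, for all $\lambda$ at once.

\smallskip\noindent\emph{Step 4: the limit.}
Let $S_\lambda=\max_{|u_k|\le M}\{\cA(u_k)-u_k^2-N^{-1/3}e_\lambda(k)\}$. Use \eqref{eq:VU}, \eqref{eq:airy}, the reflection symmetry of $\cA$ and Skorokhod's representation. They give a coupling in which $\max_\lambda|X'_\lambda-(S_\lambda-\tau)|\to0$.

Adding a constant to $\cA$ adds the same constant to $S_\lambda$. So $\PP[|S_\lambda-\tau|\le\eta]$ is at most the total-variation distance between the laws of $\cA$ and $\cA+3\eta$ on $[-M,M]$. This bound is free of $N$ and $\lambda$. It tends to $0$ with $\eta$, by (F6) and the continuity of translations in $L^1$. Finally, by (F6), dropping the restriction $|u_k|\le M$ changes $\PP[S_\lambda>\tau]$ by an amount that vanishes uniformly as $M\to\infty$.
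\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Write $\lambda=\lambda_N$ and $\rho=\rho(\lambda)\le2N$. Take $L=\lceil6\eps^{-1}\log N\rceil$. The hypothesis gives $L=o(\rho)$, $\log N=o(\rho)$ and $\Delta\to0$.

Let $\theta>1$, and fix $\eta>0$ with $(1+\eta)(1+3\sqrt\eta)^2<\theta$. For an active pair, put $i=a_\lambda+\lceil\eta\rho\rceil$ and $j=b_\lambda+\lceil\eta\rho\rceil$. Then $(\sqrt i+\sqrt j)^2\le(1+3\sqrt\eta)^2\rho$ for large $N$. By (F2), $G(i,j)$ is at most a sum of $i$ i.i.d.\ exponentials plus a sum of $j$ i.i.d.\ exponentials, with total mean $(\sqrt i+\sqrt j)^2$. Chernoff's bound for each sum gives
\[
\PP[G(a_\lambda+L,b_\lambda+L)>\theta\rho-16L]\le2e^{-c\rho},\qquad c=c(\eta)>0 .
\]
By Proposition~\ref{prop:coup}, \eqref{eq:lpp} and a union bound, $\PP[\cG_t^c]\le2N^2e^{-c\rho}$ for $t=(\theta\rho-16L)/\eps$. Now use \eqref{eq:upper}.

Let $\theta<1$, and fix $\eta\in(0,1)$ with $(1-\sqrt\eta)^2>\theta$. Take a pair $(x,k)$ attaining $\rho$, with values $a,b$. If $a,b\ge\eta\rho$, then (F1) and the last part of Corollary~\ref{cor:lpp} give the result. Otherwise, by particle-hole symmetry, suppose that $a<\eta\rho$. The leftmost particle of the $k$-projection then starts with at least $b\ge(1-\sqrt\eta)^2\rho$ holes to its right. Its position is dominated by a walk with rates $1$ and $q$, reflected at its starting site. At time $t=\theta\rho/\eps$, this walk has moved by $\theta\rho+O(\sqrt{\rho/\eps}+1/\eps)=\theta\rho+o(\rho)$ in probability. So $\PP[\lambda_t\in\cN_L]\to0$, and Lemma~\ref{lem:mallows} finishes the proof.
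\end{proof}

\section{From the line to an interval: Hecke algebra}\label{sec:hecke}

This section contains the proof of Proposition~\ref{prop:hecke}.

\subsection{A first-moment formula}

Consider arrays of labels on a finite interval $I$. Let $T_y$ be the Markov kernel that exchanges the labels at $y$ and $y+1$, surely if they are increasing and with probability $q$ otherwise. The generator of the shuffle on $I$ is $\sum_y(T_y-1)$. These kernels satisfy the braid relations and $T_y^2=\eps T_y+q$, which are the relations of the Hecke algebra \cite{DR}.

So, for a permutation $\sigma$ of $I$, the product $T_\sigma$ along a shortest sequence of swaps leading from $\id$ to $\sigma$ is well defined. These products span the algebra generated by the $T_y$. Since $T_\sigma$ sends $\id$ to $\sigma$, evaluation at $\id$ identifies the coefficients of $P_t$:
\begin{equation}\label{eq:expand}
P_t=\sum_\sigma P_t(\id,\sigma)\,T_\sigma .
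\end{equation}
This also holds for arrays with repeated labels, as nondecreasing relabelings commute with each $T_y$. Define $J_\sigma$ like $J_t$, with $\sigma$ in place of $\zeta_t$.

\begin{lemma}\label{lem:moment}
Let $\omega\subset I$ be a set of particles, and let $g(y)$ count those at sites $\le y$. Let $g'$ be the same count after $T_\sigma$ is applied. Then
\[
\EE\big[q^{-g'(y)}\big]=1+\eps\sum_{x\in\omega:\ \sigma^{-1}(x)\le y}q^{J_\sigma(x,y)-g(x)} .
\]
\end{lemma}
\begin{proof}
We use induction on the number of inversions of $\sigma$. For $\sigma=\id$ the sum telescopes. For a function $f$ write $\mathcal Df(y)=f(y-1)+qf(y+1)-qf(y)$. Checking the four occupations of $y$ and $y+1$ shows that $T_y$ replaces $q^{-g(y)}$ by $\mathcal D(q^{-g})(y)$ in expectation, for any counting function $g$. It leaves the other values unchanged.

Put $f_\sigma(y)=\mathbf 1[\sigma^{-1}(x)\le y]\,q^{J_\sigma(x,y)}$. Suppose that $\sigma(y)<\sigma(y+1)$, and that $\sigma'$ is obtained by exchanging these labels. Since $\mathcal D1=1$, it suffices to show that $f_{\sigma'}(y)=\mathcal Df_\sigma(y)$ for each $x$. There are four cases.
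\begin{itemize}
\item If $\sigma^{-1}(x)>y+1$, both sides vanish.
\item If $\sigma(y+1)=x$, both sides equal $q^{J_\sigma(x,y+1)+1}$.
\item If $\sigma(y)=x$, then $f_\sigma(y-1)=0$ and $f_\sigma(y)=f_\sigma(y+1)$, so both sides vanish.
\item If $\sigma^{-1}(x)<y$, all the indicators equal $1$. The function $-J_\sigma(x,\cdot)$ is a counting function of $\{i:\sigma(i)\le x\}$, and $T_y$ acts deterministically on this configuration. So the identity is the one checked above.\qedhere
\end{itemize}
\end{proof}

\subsection{The extended deck}

\begin{proof}[Proof of Proposition~\ref{prop:hecke}]
Take $I=\{1-X,\dots,N+X\}$ with $X>L$. Extend $\lambda$ by the label $+\infty$ on the left and $-\infty$ on the right, and run the shuffle on $I$. Fix $k$, and let $g_t(y)$ count the labels $\le k$ at sites $\le y$. We always have $g_t(0)\ge0$ and $g_t(N)\ge k$. So the basic coupling gives $a_{\lambda_t}(\cdot,k)\le g_t$ on $\{0,\dots,N\}$. Therefore $\lambda_t\in\cN_L$ as soon as, for every $k$,
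\begin{equation}\label{eq:two}
g_t(N-k-L)=0\qquad\text{and}\qquad g_t(N-k+L)=L .
\end{equation}
The first condition excludes particles at sites $\le N-k-L$. The second excludes holes at sites $>N-k+L$.

By \eqref{eq:expand}, we may sample the extended process at time $t$ by drawing $\sigma$ from $P_t(\id,\cdot)$ and then applying $T_\sigma$. Fix a $\sigma$ for which $J_\sigma$ satisfies the inequalities defining $\cG_t$. We bound the sum in Lemma~\ref{lem:moment}, with $g=g_0$ and $y=N-k-L$.

Let $x\in[N]$ hold a particle. If $(x,k)$ is active, then $J_\sigma(x,y)\ge J_\sigma(x,N-k)\ge g(x)+L$. If not, then $b_\lambda(x,k)=0$, so $g(x)=x+k-N$ and $J_\sigma(x,y)\ge x-y=g(x)+L$. These terms contribute at most $kq^L$. For $x>N$ we again have $g(x)=x+k-N$, so
\[
J_\sigma(x,y)-g(x)=L+\#\{i\le y:\sigma(i)>x\}.
\]
These exponents are distinct for distinct $x$ with $\sigma^{-1}(x)\le y$. So these terms contribute at most $q^L/\eps$. By Markov's inequality,
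\[
\PP[g_t(y)\ge1\mid\sigma]\le\frac{\EE[q^{-g_t(y)}-1\mid\sigma]}{q^{-1}-1}\le Nq^L/\eps .
\]

Now reflect both sites and labels by $i\mapsto N+1-i$. This preserves the dynamics and the form of the extension. It sends $(x,k)$ to $(N-x,N-k)$, and exchanges $a_\lambda$ with $b_\lambda$ and the two conditions in \eqref{eq:two}. It also preserves our assumption on $\sigma$, because
\[
J_\sigma(x,N-k)-a_\lambda(x,k)=\#\{i\le N-k:\sigma(i)>x\}-b_\lambda(x,k).
\]
So the second condition fails with probability at most $Nq^L/\eps$ as well. The total over $k$ is at most $2N^2q^L/\eps\le\Delta$.

Finally let $X\to\infty$. Almost surely there are edges arbitrarily far out on both sides with no ring before time $t$. Hence the finitely many values of $J_\sigma$ that we used converge in law to those of $J_t$.
\end{proof}

\section{Coalescence time bound}\label{sec:coal}

\begin{proof}[Proof of Proposition~\ref{prop:coal}]
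Fix $k$. The diagram $Y_k$ loses each removable box at rate $1$, and gains each addable box of the $k\times(N-k)$ rectangle at rate $q$. Let $\mathcal L$ be this generator. Put
\[
\gamma=\min(3,q^{-1/2}),\qquad\Phi(Y)=\sum_{(i,j)\in Y}\gamma^{i+j-2}.
\]
Considering $q\ge1/9$ and $q<1/9$ separately gives $q\gamma\le1/\gamma$, $1+q-2/\gamma\ge\eps^2/4$ and $\log\gamma\le3\eps/2$.

Suppose that $Y'$ is $Y$ minus one box, of weight $w$. This box contributes $-(1+q)w$ to $\mathcal L\Phi(Y)-\mathcal L\Phi(Y')$. The only other contributions come from the two adjacent diagonals. On each of them at most one of two things happens: a box of weight $\gamma w$ is addable to $Y$ only, or a box of weight $w/\gamma$ is removable from $Y'$ only. Each diagonal thus contributes at most $w/\gamma$, and
\[
\mathcal L\Phi(Y)-\mathcal L\Phi(Y')\le-\tfrac14\eps^2\big(\Phi(Y)-\Phi(Y')\big).
\]
By telescoping, this holds whenever $Y'\subset Y$.

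Under the basic coupling, run one chain from the empty diagram and one from the intersection of the $L\times L$ square with the rectangle. They stay ordered, and they enclose $Y_k$ for every starting deck in $\cN_L$. Initially their values of $\Phi$ differ by at most $N^2\gamma^{2L}\le N^2e^{3\eps L}$. At time $16L/\eps$ the expected difference is therefore at most $N^2e^{-\eps L}$. The difference is at least $1$ unless the two chains agree.

Summing over $k$, the chains from all decks in $\cN_L$ agree at that time with probability at least $1-\Delta$. A stationary chain starts in $\cN_L$ with probability at least $1-\Delta$, by Lemma~\ref{lem:mallows}.
\end{proof}

\section{Coupling ASEP with TASEP: the six-vertex model}\label{sec:coup}

It remains to prove Proposition~\ref{prop:coup}. We construct the coupling for the stochastic six-vertex model and then take a limit.

\subsection{The model in terms of oscillators}

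Take a grid with $m$ rows, numbered upwards, and $m'$ columns. Fix $z\in(0,1)$. A path enters each row from the left, and none enters from below. Paths move up and right, with at most one on each edge. A path that is alone at a vertex goes straight with probability
\[
\frac{1-z}{1-qz}\ \text{ if it is horizontal},\qquad\frac{q(1-z)}{1-qz}\ \text{ if it is vertical},
\]
and turns otherwise. Let $H^q(x)$ be the number of paths leaving through the top of the first $x$ columns. It equals the number of empty horizontal edges just to the right of column $x$.

Put $p=\sqrt q$ and $s_c=\sqrt{1-q^c}$. At a vertex, consider the orthonormal vectors $|n,\alpha,\beta\rangle$ with $n\in\Z_{\ge0}$ and $\alpha,\beta\in\{0,1\}$. Here $\alpha=1$ means that the horizontal edge is \emph{empty}, and $\beta=1$ that the vertical edge is \emph{occupied}. Let $R$ be the unitary operator, from incoming to outgoing edges, that fixes the vectors with $\alpha\ne\beta$ and satisfies
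\[
R|c,0,0\rangle=p^c|c,0,0\rangle+s_c|c-1,1,1\rangle,\qquad
R|c-1,1,1\rangle=s_c|c,0,0\rangle-p^c|c-1,1,1\rangle .
\]
It preserves the \emph{content} $c=n+\alpha$.

Let $B=\ell^2(\Z_{\ge0}^m)$ hold the variables $n$ of one column, and let $\Lambda=(\C^2)^{\otimes m}$ hold the variables $\alpha$. Applying $R$ up the column gives a unitary operator
\[
R_m\cdots R_1:\ \Lambda\otimes B\otimes\C^2\to B\otimes\Lambda\otimes\C^2 .
\]
Apply it to the first $x$ columns in turn, with all incoming boundary values of $\alpha$ and $\beta$ equal to $0$. This defines an isometry
\[
W_x:\ B^{\otimes x}\to B^{\otimes x}\otimes\Lambda\otimes(\C^2)^{\otimes x}.
\]
Let $\Pi_\xi$ project on the pattern $\xi$ of outgoing vertical edges. Let $\Pi_r$ project on the vectors of $\Lambda$ with $r$ empty edges.

\begin{lemma}\label{lem:trace}
Let the array $\mathbf n$ have independent entries with $\PP[n=j]=(1-z)z^j$. The six-vertex model has top pattern $\xi$ with probability $\EE\|\Pi_\xi W_{m'}|\mathbf n\rangle\|^2$.
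\end{lemma}
\begin{proof}
Expand $W_{m'}|\mathbf n\rangle$ as a sum over path configurations. The variable $n$ changes exactly at the vertices where a lone path turns, and these vertices determine the configuration. So the terms are orthogonal, and each squared norm is a product over vertices. A lone path going straight contributes $q^n$ if it is horizontal and $q^{n+1}$ if it is vertical. A turning path contributes one minus this. Since $\EE q^n=(1-z)/(1-qz)$, averaging gives the six-vertex weights.
\end{proof}

\subsection{Quantum group symmetry}

We recall standard facts about $U_p(\mathfrak{gl}_m)$; see \cite{KS}. The weight of a basis vector is $(c_1,\dots,c_m)$, where $c_i$ is the total content of row $i$, and $K_i=p^{c_i-c_{i+1}}$. The generator $E_i$ moves one unit from row $i+1$ to row $i$, when this is possible. Its coefficient is $1$ on $\Lambda$, and $\sqrt{[n_i+1]_p[n_{i+1}]_p}$ on $B$, where $[n]_p=p^{1-n}(1-q^n)/\eps$. On a tensor product it acts by
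\[
E_i\otimes K_i^{-1/2}+K_i^{1/2}\otimes E_i ,
\]
and always $F_i=E_i^*$. The vertical edges carry the trivial action.

These modules are orthogonal sums of finite-dimensional irreducible modules $V_\nu$. Here $\nu$ is a partition with at most $m$ parts, and the character of $V_\nu$ is the Schur polynomial $\mathsf s_\nu$. We have $B=\bigoplus_{j\ge0}V_{(j)}$, and $V_\nu\otimes B$ decomposes by the usual Pieri rule.

\begin{lemma}\label{lem:sym}
The isometry $W_x$ is a module map.
\end{lemma}
\begin{proof}
It suffices to treat one column. The column operator is unitary and preserves weights, so we need only check that it intertwines each $E_i$. The factors $R_j$ with $j\ne i,i+1$ commute with both the incoming and the outgoing action of $E_i$. This leaves $R_{i+1}R_i$.

If row $i+1$ has content $0$, both actions vanish. Otherwise $E_i$ changes the contents of rows $i,i+1$ from $(c,d+1)$ to $(c+1,d)$. Let $e$ and $e'$ be $\eps p^{(c+d)/2}E_i$ on $\Lambda\otimes B$ and on $B\otimes\Lambda$. Label the vectors of given contents by $\alpha_i\alpha_{i+1}$. From the definitions,
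\[
\begin{array}{c|c|c}
&\text{image under }e&\text{image under }e'\\\hline
|00\rangle&s_{c+1}s_{d+1}|00\rangle&s_{c+1}s_{d+1}|00\rangle\\
|10\rangle&p\,s_cs_{d+1}|10\rangle&s_cs_{d+1}|10\rangle\\
|01\rangle&s_{c+1}s_d|01\rangle+\eps p^d|10\rangle&p\,s_{c+1}s_d|01\rangle+\eps p^c|10\rangle\\
|11\rangle&p\,s_cs_d|11\rangle&p\,s_cs_d|11\rangle
\end{array}
\]
Now use the labels $\alpha_i\alpha_{i+1}\beta$, and let $R^{c,d}$ be $R_{i+1}R_i$ on contents $(c,d)$. It fixes $001$ and $110$. In the bases $(000,101,011)$ and $(100,010,111)$, the images of the basis vectors are the rows of
\[
\begin{pmatrix}p^{c+d}&s_c&p^cs_d\\ s_cp^d&-p^c&s_cs_d\\ s_d&0&-p^d\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}p^d&0&s_d\\ s_cs_d&p^c&-s_cp^d\\ -p^cs_d&s_c&p^{c+d}\end{pmatrix}.
\]
We need $e'R^{c,d+1}=R^{c+1,d}e$. This is immediate on $001$ and $110$. On the other vectors, using $s_j^2=1-q^j$, both sides give the following coordinates:
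\begin{align*}
000&\mapsto s_{c+1}s_{d+1}\,(p^{c+d+1},\ s_{c+1},\ p^{c+1}s_d),\\
101&\mapsto p\,s_cs_{d+1}\,(s_{c+1}p^d,\ -p^{c+1},\ s_{c+1}s_d),\\
011&\mapsto(s_{c+1}s_{d+1}^2,\ -\eps p^{c+d+1},\ -p^{d+2}s_{c+1}s_d),\\
100&\mapsto p\,s_cs_{d+1}\,(p^d,\ 0,\ s_d),\\
010&\mapsto(1-q^{c+1}-q^{d+1}+q^{c+d+1},\ p^{c+1}s_{c+1}s_d,\ -p^{d+2}s_c^2s_d),\\
111&\mapsto p\,s_cs_d\,(-p^{c+1}s_d,\ s_{c+1},\ p^{c+d+1}).
\end{align*}
Vectors with $n=-1$ appear only with the factor $s_0=0$, so $c=0$ and $d=0$ are included.
\end{proof}

The next lemma computes the law of $H^q(x)$ on one isotypic component. Averaged over $\nu$, it is a form of the identity in \cite{Bo,BO}.

\begin{lemma}\label{lem:eig}
On the $V_\nu$-isotypic component of $B^{\otimes x}$, the operator $W_x^*\Pi_rW_x$ is a scalar $w_r(\nu)$. These scalars are determined by the polynomial identity
\begin{equation}\label{eq:gen}
\sum_{r=0}^mw_r(\nu)\,(-v;q)_{m-r}=\prod_{i=1}^m\big(1+vq^{\nu_i+m-i}\big).
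\end{equation}
\end{lemma}
\begin{proof}
Let $V$ be any copy of $V_\nu$ in $B^{\otimes x}$. By Schur's lemma, the compression of $W_x^*\Pi_rW_x$ to $V$ is a scalar $w_r$. We show that these scalars satisfy \eqref{eq:gen}. This suffices, because the eigenspaces of the self-adjoint module map $W_x^*\Pi_rW_x$ are submodules.

Let $\delta=(m-1,\dots,1,0)$, and let $Q$ act on the weight $(c_i)$ by $q^{\sum_i\delta_ic_i}$. For an operator $O$ on the target of $W_x$, put
\[
\varphi(O)=\tr_V(QW_x^*OW_x)/\tr_VQ ,
\]
where $\tr_V$ is the trace of the compression to $V$. Then $\varphi(\Pi_r)=w_r$. Since $QE_i=qE_iQ$, Lemma~\ref{lem:sym} and cyclicity of the trace give $\varphi(E_iO)=q\varphi(OE_i)$.

Let $\alpha$ be a basis vector of $\Lambda$ with $(\alpha_i,\alpha_{i+1})=(1,0)$, and let $\alpha'$ have these two entries exchanged. For $O=K_i^{-1/2}\otimes|\alpha'\rangle\langle\alpha|$, the relation $K_i^{-1/2}E_i=p^{-1}E_iK_i^{-1/2}$ gives
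\begin{align*}
E_iO&=p^{1/2}E_iK_i^{-1/2}\otimes|\alpha'\rangle\langle\alpha|+1\otimes|\alpha\rangle\langle\alpha|,\\
OE_i&=p^{-3/2}E_iK_i^{-1/2}\otimes|\alpha'\rangle\langle\alpha|+1\otimes|\alpha'\rangle\langle\alpha'| .
\end{align*}
Hence the probability measure $\mu(\alpha)=\varphi(1\otimes|\alpha\rangle\langle\alpha|)$ satisfies $\mu(\alpha)=q\mu(\alpha')$. So, given that there are $r$ empty edges, their rows have law proportional to $q^{-\sum_ii\alpha_i}$. It follows that
\[
\mu[\alpha_1=\dots=\alpha_k=0]=\sum_rw_r\binom{m-k}{r}_q\Big/\binom mr_q=\sum_rw_r\binom{m-r}k_q\Big/\binom mk_q .
\]

On the other hand, the outgoing edges of the first $k$ rows are all occupied exactly when no path turns in those rows. This event therefore pulls back under $W_x$ to the operator $q^{c_1+\dots+c_k}$, and
\[
\mu[\alpha_1=\dots=\alpha_k=0]=\frac{\mathsf s_\nu(q^{\delta+(1^k)})}{\mathsf s_\nu(q^\delta)}=\frac{\mathsf s_{(1^k)}(q^{\delta+\nu})}{\mathsf s_{(1^k)}(q^\delta)} .
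\]
The last equality follows by transposing the determinants in the bialternant formula. Since $\mathsf s_{(1^k)}(q^\delta)=q^{\binom k2}\binom mk_q$, we obtain
\[
\sum_rw_r\,q^{\binom k2}\binom{m-r}k_q=\mathsf s_{(1^k)}(q^{\delta+\nu}).
\]
Multiply by $v^k$ and sum over $k$. The $q$-binomial theorem gives \eqref{eq:gen}.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $\ell(\nu)$ be the number of nonzero parts of $\nu$. If $r$ has law $w_r(\nu)$, then $r\le\ell(\nu)$ and $\PP[\ell(\nu)-r\ge j]\le q^j/\eps$.
\end{lemma}
\begin{proof}
Multiply the factors on the right of \eqref{eq:gen} in the order $i=m,\dots,1$, using
\[
(-v;q)_h\,(1+vq^{h+n})=q^n(-v;q)_{h+1}+(1-q^n)(-v;q)_h .
\]
This shows that $r$ is the final value of a counter that starts at $0$ and, at step $i$, increases by one with probability $1-q^{\nu_i+r'}$, where $r'$ is its current value. Zero parts never increase it. At a nonzero part it fails to increase with probability at most $q^{r'+1}$.

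So $\ell(\nu)-r$ is nonnegative, and is stochastically at most a sum $\chi$ of independent geometric variables with ratios $q,q^2,\dots$. We have $\EE v^\chi=(q;q)_\infty/(qv;q)_\infty$. By Euler's identity, $\PP[\chi=j]=q^j(q;q)_\infty/(q;q)_j\le q^j$.
\end{proof}

\subsection{The coupling}

\begin{proof}[Proof of Proposition~\ref{prop:coup}]
Apply the Pieri rule one column at a time. This splits $B^{\otimes m'}$ into orthogonal subspaces $\mathcal H_{\boldsymbol\nu}\cong V_{\nu^{m'}}$. They are indexed by the sequences $\boldsymbol\nu=(\emptyset=\nu^0,\nu^1,\dots,\nu^{m'})$ in which each $\nu^x/\nu^{x-1}$ is a horizontal strip. On $\mathcal H_{\boldsymbol\nu}$, the first $x$ tensor factors lie in the $V_{\nu^x}$-isotypic component. Define a joint law by
\[
\PP[\boldsymbol\nu,\xi]=(1-z)^{mm'}z^{|\nu^{m'}|}\tr_{\mathcal H_{\boldsymbol\nu}}\big(W_{m'}^*\Pi_\xi W_{m'}\big)\ \ge0 .
\]
By Lemma~\ref{lem:trace}, $\xi$ is the top pattern of the six-vertex model. The law of $\boldsymbol\nu$ is $(1-z)^{mm'}z^{|\nu^{m'}|}\dim V_{\nu^{m'}}$. This is a Schur process, and it does not depend on $q$.

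The event $H^q(x)=r$ pulls back to $(W_x^*\Pi_rW_x)\otimes1$. By Lemma~\ref{lem:eig}, it has probability $w_r(\nu^x)$ given all of $\boldsymbol\nu$. By Lemma~\ref{lem:shift},
\begin{equation}\label{eq:s6v}
H^q(x)\le\ell(\nu^x),\qquad\PP[\ell(\nu^x)-H^q(x)\ge j\mid\boldsymbol\nu]\le q^j/\eps .
\end{equation}
Letting $q\to0$ with $z,m,m'$ fixed shows that $(\ell(\nu^x))_x$ has the law of $H^0$. So \eqref{eq:s6v} is a coupling of $H^q$ and $H^0$ with the same $z$, and the bound persists when we condition only on $H^0$.

Now fix $q$ and let $z\to1$, with $m=\lfloor\eps t/(1-z)\rfloor$ and $m'=2m$; the case $t=0$ is trivial. We use the convergence of the six-vertex model to ASEP \cite{Ag}. If the two straight-going probabilities are $\kappa$ and $q\kappa$, with $\kappa\to0$ and $m\kappa\to T$, then $m-H^q(m+y)$ converges to $J_T(0,y)$ in finite-dimensional distributions. For $H^q$ we have $\kappa\sim(1-z)/\eps$, so $T=t$. For $H^0$ we have $\kappa=1-z$, so $T=\eps t$.

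The coupled integer vectors are therefore tight on any finite interval of sites. In a subsequential limit all point probabilities converge, so \eqref{eq:s6v} gives both assertions of the proposition.
\end{proof}

\end{document}
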